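# Ordinary Rounding Suffices: Polynomial-Modulus LWR from Worst-Case Lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Learning with rounding (LWR) reveals the leading bits of random inner products with a secret vector. It is the standard deterministic counterpart of learning with errors (LWE). The published reductions from LWE to LWR need a modulus that exceeds the number of samples. Fixed polynomial parameters have been reached only by changing the rounding function or the input distribution.

We prove that standard decisional LWR is hard with a fixed polynomial modulus and no a priori bound on the number of samples. The result holds for every such modulus $q$, prime or composite, even for some $q=N^{o(1)}$, and for every rounding modulus $2\le p\le\operatorname{polylog}N$, where $N$ is the dimension. The only assumption is subexponential hardness of LWE. It holds if, for some $\beta>1/2$, worst-case GapSVP or SIVP with quasi-polynomial approximation factors has no quantum circuits of size $2^{O(n^\beta)}$.

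The proof constructs a hard error law with an atom at the edge of its support, and uses it to fill the boundary of the rounding interval exactly. It also gives hardness of LWE with errors uniform on a long interval, again without a sample bound. Whether polynomial hardness of LWE suffices remains open.

## 1 Introduction

Rounding is the most direct way to remove the randomness from a lattice assumption. One computes an inner product and discards its low-order part. This paper addresses the following question.

> **Can worst-case lattice hardness make ordinary rounding pseudorandom, with one polynomial modulus for every polynomial number of samples?**

**Learning with rounding.** Banerjee, Peikert, and Rosen [BPR12] introduced LWR to construct low-depth pseudorandom functions. Their reduction rounds an LWE sample and fails when the error crosses a rounding boundary. This happens with probability at least about $1/q$ per sample, so they take $q$ superpolynomial. They left polynomial moduli open.

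Alwen, Krenn, Pietrzak, and Wichs [AKPW13] obtained a polynomial modulus when the number $m$ of samples is fixed in advance. Bogdanov, Guo, Masny, Richelson, and Rosen [BGMRR16] allowed $m=O(q/(Kp))$ for LWE errors bounded by $K$; see also [BLLSS15, AA16]. In all of these results $q$ grows at least linearly with $m$. Known hardness results for LWE with uniform errors also bound the number of samples [DM13, MP13]. Newton and Richelson [NR23] showed that a natural class of pointwise reductions cannot remove the restriction for LWR.

**Nonstandard rounding.** Montgomery [Mon18] removed the sample bound for a lattice-rounding variant whose inputs depend on the secret. Qian [Qia26] obtained uniform inputs for learning with algebraic rounding (LAR), where a label is a sum of polynomially many correlated floors. That paper explicitly leaves ordinary scalar LWR unresolved.

### 1.1 Our Results

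For a uniform secret $w\in\mathbb Z_q^N$, the LWR samples are
$$\bigl(a,\ \lfloor\langle a,w\rangle\rfloor_p\bigr),\qquad a\leftarrow\mathbb Z_q^N,\qquad \lfloor x\rfloor_p:=\lfloor px/q\rfloor\quad(0\le x<q).$$
Ideal samples round an independent uniform residue instead. Logarithms are base two.

> **Theorem 1.1 (Main reduction).** Fix $\beta\in(1/2,1)$ and $\lambda\in(1/\beta-1,\,1)$. Suppose that for every constant $c$, no family of quantum circuits of size $2^{O(n^\beta)}$ solves GapSVP with approximation factor $2^{(\log n)^c}$ in infinitely many dimensions $n$, or suppose the same for SIVP. Then there is $\delta>0$ such that the following holds for every $C\ge1$, all sufficiently large $N$, and all integers
> $$2^{(\log N)^\lambda}\le q\le N^C,\qquad 2\le p\le(\log N)^C .$$
> Every quantum circuit of size $2^{(\log N)^{1+\delta}}$ distinguishes real from ideal classical LWR samples with advantage at most $2^{-(\log N)^{1+\delta}}$.

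The parameters are fixed before the adversary, which may read as many samples as its size permits. For example, the leading bit of $\langle a,w\rangle\bmod q$ is a weak pseudorandom function when $q$ is the least power of two above $N$.

The worst-case step is the standard quantum reduction to LWE. All other steps are classical, so classical hardness of LWE gives classical hardness of LWR (Theorem 7.3). The same theorem covers LWE with errors uniform on an interval of length at least $\lfloor q/p\rfloor$.

**Scope.** The hypothesis is stronger than the one behind LAR, which needs only polynomial hardness at polynomial approximation factors. It is still far from the known algorithms: block reduction [Sch87] takes time $2^{n/\operatorname{polylog}n}$ at quasi-polynomial factors. The security we prove is quasi-polynomial, and we state it for nonuniform circuits. We do not treat $p=N^{\Omega(1)}$.

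### 1.2 Technical Overview

The proof follows the chain
$$\{\mathsf{GapSVP},\mathsf{SIVP}\}\ \xrightarrow{\ \S8\ }\ \text{LWE}\ \xrightarrow{\ \S7\ }\ \text{table LWE}\ \xrightarrow{\ \S5,\ \S6\ }\ \text{interval LWE}\ \xrightarrow{\ \S4\ }\ \text{LWR}.$$
We describe it from the target backward.

**I. The error law behind rounding.** An LWR label hides the position of $\langle a,w\rangle$ inside an interval of length about $q/p$. It therefore suffices to prove hardness for errors uniform on such an interval. Adding independent noise to an error of width $r$ reproduces this law except within $O(r)$ of the two endpoints. That defect is the source of the earlier sample bounds.

To remove it, we need a hard error law that equals zero with some probability $\omega$ and is otherwise positive. Only $O(r)$ points need repair, so $\omega$ may be as small as a fixed negative power of $q$.

**II. A secret that reads few cells.** In *table LWE* the public input is a $t\times J$ table $A$. The secret $\mu$ selects one cell in each row. A sample reveals the sum $A[\mu]$ of the selected cells, up to a coarse error.

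The reduction builds a second table $Y$ over $\mathbb Z_q$. Viewing both tables on the circle, it makes each nonzero cell of $Y$ approximate the corresponding cell of $A$ plus a margin $\Delta$. It sets a cell of $Y$ to exactly zero only where $A$ is near zero. Hence $Y[\mu]$ is approximately $A[\mu]+f\Delta$, where $f$ counts the nonzero selected cells.

Suppose the sample says that $A[\mu]$ is near zero. If $f=0$, then $Y[\mu]$ is exactly zero. If $f\ge1$, the margin makes it positive. The reduction need not know which case occurred. Coarse information has thus produced a sharp edge.

**III. Masks that restore uniform inputs.** The table $Y$ has visibly too many zeros. We arrange that its cells are independent, and that each is a mixture of an LWE error and a uniform residue. The cells can then serve as the errors of a second LWE instance, whose secrets the reduction chooses itself.

This instance masks every cell that $\mu$ does not select. A uniform offset in each row masks the selected cell. The masks are linear, so they become part of the LWR secret and add no error.

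**IV. One modulus for every sample budget.** The atom has mass $\omega=\rho^t$, where $\rho$ is the probability of a zero cell. The requirement on $\omega$ allows $t$ to be nearly $\log q$. With $J$ close to $N$ and $q$ polynomial, the table secret has nearly $\log^2N$ bits, and it can encode an LWE instance of nearly that dimension $n$. Polynomial time in $N$ is then about $2^{\sqrt n}$, which explains the threshold $\beta>1/2$. The simulated error law is exact, so no per-sample statistical loss accumulates.

### 1.3 Applications and Relation to Prior Work

**Boundary mass.** Qian [Qia26] supplies missing boundary mass with marked affine maps and then calibrates a positive mixture. We follow that general plan. His construction cancels carries between coordinates of a high-dimensional label. A scalar label has no second coordinate, and our one-sided error comes from the table secret instead.

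**Sparse secrets and masks.** The reduction to table LWE adapts the lossy-matrix arguments for short and sparse secrets [GKPV10, BLPRS13, Mic18, GVV22]. Vardi [Var26] uses tables with one relevant entry per block to prove hardness of learning juntas from subexponential LWE, and the threshold $1/\beta-1$ appears there as well. Masking with many secrets and one public vector goes back to [PW08]. Mixtures of an atom and uniform noise were related to LWE in [YZ21]. The last step, from uniform errors to rounding, is the rejection argument of [BGMRR16]. The new ingredients are the sampler of Section 6 and its combination with these masks.

**Compatibility with the lower bound.** The reductions excluded in [NR23] act on each sample separately and preserve the dimension and modulus. Ours changes both, shares hidden randomness across samples, and uses two LWE instances.

**Weak pseudorandom functions.** Section 8.2 obtains a weak PRF consisting of one inner product and one floor. For each key it has a depth-two threshold circuit.

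**Organization.** Sections 2 and 3 define the problems. Sections 4 and 5 give the last two reductions, and Section 6 constructs the sampler they need. Section 7 completes the chain and chooses parameters. Section 8 derives the applications. The longer game-based proofs are in Appendix A.

## 2 Preliminaries

### 2.1 Probability Laws and Circuits

A law on $\mathbb Z$ is *$K$-bounded* if it is supported on $[-K,K]$. We reduce integer laws modulo $q$ when needed. We write $*$ for convolution, $\xi^-$ for the reflection $x\mapsto\xi(-x)$, and $\mathbf 1_I$ for the indicator of $I$. The uniform law on a finite set $X$ is $\mathsf U(X)$.

Distinguishers are nonuniform circuits with classical inputs. They are either all classical or all quantum, and our proofs cover both cases. A circuit of size $S$ reads at most $S$ samples. A problem is *$S$-hard* if every circuit of size $S$ has advantage at most $1/S$.

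Our reductions may sample exactly from arbitrary finite laws. Each input-dependent random choice is a random lookup table of polynomial size, and all coins can be fixed by averaging.

> **Lemma 2.1 (Leftover hash lemma [DORS08]).** Let $x$ be uniform on a set $X$. Let $h:X\to Z$ be drawn independently from a universal family, and let $\Lambda$ be a fixed function on $X$ with at most $v$ values. Then $(h,h(x),\Lambda(x))$ is within statistical distance $\frac12\sqrt{v|Z|/|X|}$ of $(h,z,\Lambda(x))$, where $z$ is independent and uniform on $Z$.

### 2.2 Learning with Errors

> **Definition 2.2 (LWE).** The real samples of $\mathsf{LWE}(n,q,\chi)$ are $(a,\langle a,s\rangle+e)$. They share one uniform $s\in\mathbb Z_q^n$ and have independent $a\leftarrow\mathbb Z_q^n$ and $e\leftarrow\chi$. Ideal samples are uniform. We write $\mathrm{Adv}_{n,q,\chi}(S)$ for the largest advantage of a circuit of size $S$.

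Let $\Gamma_n$ be the law obtained by rounding to the nearest integer a real Gaussian with density proportional to $e^{-\pi x^2/(9n)}$.

> **Assumption 2.3 (Subexponential LWE with exponent $\beta$).** For every constant $c$, all sufficiently large $n$, and all $n\le q\le2^{(\log n)^c}$, no circuit of size $2^{n^\beta}$ has advantage at least $1/2$ against $\mathsf{LWE}(n,q,\Gamma_n)$ given $m_0=\lceil(n+1)\log q\rceil+2n$ samples.

This form involves few samples and constant advantage. Our reduction uses many samples and small advantages, but it accepts any bounded error law. The next lemma connects the two.

> **Lemma 2.4 (Many samples).** Suppose Assumption 2.3 holds with $\beta\in(1/2,1)$. For every $c$, all sufficiently large $n$, and all $n\le q\le 2^{(\log n)^c}$, there is an $n^2$-bounded law $\chi$ such that $\mathsf{LWE}(n,q,\chi)$ is $2^{n^\beta/10}$-hard.

The proof, by random subset sums as in [Reg09], is in Appendix A.1.

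## 3 Learning with Rounding

> **Definition 3.1 (Decisional LWR).** The real samples of $\mathsf{LWR}(N,q,p)$ are $(a,\lfloor\langle a,w\rangle\rfloor_p)$. They share one uniform $w\in\mathbb Z_q^N$ and have independent uniform $a$. Ideal samples are $(a,\lfloor z\rfloor_p)$, with $a$ and $z\in\mathbb Z_q$ independent and uniform.

When $p\mid q$, the ideal labels are uniform. In general, each fiber of $\lfloor\cdot\rfloor_p$ is an interval of length at least
$$B:=\lfloor q/p\rfloor\ge q/(2p).$$

> **Definition 3.2 (Interval LWE).** Fix public lengths $B_1,\dots,B_M\in[B,q]$. The $l$-th real sample is $(v,\langle v,w\rangle-e)$, where $v\leftarrow\mathbb Z_q^N$ and $e\leftarrow\{0,\dots,B_l-1\}$. All samples share one uniform $w\in\mathbb Z_q^N$. Ideal samples are uniform.

For a $t\times J$ table $A$ and $\mu\in[J]^t$, put $A[\mu]:=\sum_{i=1}^tA_{i,\mu_i}$. The cells $(i,\mu_i)$ are *read*, and the others are *unread*.

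> **Definition 3.3 (Table LWE).** For a modulus $Q$ and an error law $\varphi$, the real samples are $(A,A[\mu]+e)$, where $A\leftarrow\mathbb Z_Q^{t\times J}$ and $e\leftarrow\varphi$. They share one uniform $\mu\in[J]^t$. Ideal samples are uniform.

## 4 From Interval LWE to LWR

> **Theorem 4.1.** Suppose a circuit of size $S$ has advantage $\epsilon$ on $m$ LWR samples. Then, for some lengths, a circuit of size $\operatorname{poly}(S,N,q)$ has advantage at least $\epsilon/2$ on $M=2qm$ interval-LWE samples.

*Proof.* For each $l\le M$, draw $z_l\leftarrow\mathbb Z_q$. Let $I_l$ be the rounding fiber containing $z_l$, and set $B_l=|I_l|$. Keep the sample $(v_l,y_l)$ if $y_l$ is the left endpoint of $I_l$, and in that case output $(v_l,\lfloor z_l\rfloor_p)$.

Fix a vector $v$ and a label with fiber $I$. On real input with secret $w$, a trial outputs this pair with probability
$$\frac{|I|}{q}\cdot q^{-N}\cdot\frac{\mathbf 1_I(\langle v,w\rangle)}{|I|}=q^{-N-1}\,\mathbf 1_I(\langle v,w\rangle).$$
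On ideal input the probability is $q^{-N-1}|I|/q$. In both cases a trial is kept with probability exactly $1/q$, and kept trials have the corresponding LWR law.

The expected number of trials needed to keep $m$ samples is $qm$. By Markov's inequality, $M$ trials suffice with probability at least $1/2$, and this probability is the same in both cases. Run the distinguisher on the first $m$ kept samples, and output zero if there are fewer. Finally, fix the $z_l$ by averaging. ∎

## 5 From Table LWE to Interval LWE

Fix two integer error laws. The law $\chi$ is $K$-bounded and will be used in dimension $n$ modulo $Q$. The law $\psi_0$ is $R$-bounded and will be used in dimension $k$ modulo $q$. Here $K,R\ge1$ are integers. We require
$$N\ge tJ+k,\qquad Q\ge128\,p\,t^2K,\qquad q\ge(400\,p\,t^2R)^{t+2}.\tag{P}$$
The table error $\varphi$ is the law of $e_0-e_1-\dots-e_t$ for independent $e_i\leftarrow\chi$. It is $(t+1)K$-bounded. Define
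$$\psi:=\psi_0*\psi_0^-,\qquad \theta:=\frac1{128\,p\,t^2},\qquad \nu:=\theta\psi+(1-\theta)\,\mathsf U(\mathbb Z_q).$$
Both $\psi$ and $\nu$ are symmetric. The law $\psi$ is $2R$-bounded, and by Cauchy–Schwarz,
$$\psi(0)=\sum_y\psi_0(y)^2\ge\frac1{3R}.$$

> **Definition 5.1 (Interval sampler).** A sampler of length $B'$ draws a *type* $\pi\in\{\psi,\nu\}$ independently of its input $(A,b)$. It then outputs a table $Y\in\mathbb Z_q^{t\times J}$ and a shift $c\in\mathbb Z_q$ with the following properties.
>
> 1. On a real table-LWE sample with any fixed secret $\mu$, the value $Y[\mu]+c$ is uniform on $\{0,\dots,B'-1\}$.
> 2. On such a sample, conditional on the type, the unread cells of $Y$ are independent with law $\pi$. They are jointly independent of the read cells and $c$.
> 3. On an ideal sample, conditional on the type, all cells of $Y$ are independent with law $\pi$. They are jointly independent of $c$.

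The sampler does not know $\mu$. Theorem 6.3 constructs it for every $B'\in[B,q]$.

> **Theorem 5.2.** Assume (P). Suppose a circuit of size $S$ has advantage $\epsilon$ on $M$ interval-LWE samples. Then a circuit of size $S'=\operatorname{poly}(S,M,N,q,Q)$ has advantage at least
> $$\epsilon-2N\cdot\mathrm{Adv}_{k,q,\psi_0}(S')$$
> on $M$ table-LWE samples.

*Proof sketch.* Choose one mask secret $s_{ij}\in\mathbb Z_q^k$ for each cell. For each sample, run the sampler, draw uniform $g\in\mathbb Z_q^k$ and $u\in\mathbb Z_q^t$, and set
$$X_{ij}=\langle s_{ij},g\rangle+Y_{ij}+u_i .$$
Then $(X,g)$, with response $\sum_iu_i-c$, is a linear equation whose error is $Y[\mu]+c$. Its secret involves only the masks of read cells. LWE makes the unread cells pseudorandom, and the offsets $u_i$ make the read cells uniform. On ideal input, LWE applies to every cell. Appendix A.2 gives the full proof. ∎

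## 6 Constructing the Interval Sampler

Assume (P) throughout, and set
$$r:=2tR,\qquad \omega:=(\theta\psi(0))^t,\qquad H:=\lceil2r/\omega\rceil,\qquad \Delta:=\lfloor B/(2t)\rfloor .$$
We have $H\le5tR\,(384\,p\,t^2R)^t$ and $B\ge(400\,p\,t^2R)^{t+2}/(2p)$. Hence
$$B\ge20t^2H,\qquad \Delta\ge10tH,\qquad H\ge2r.\tag{1}$$
Define two laws on $\mathbb Z$:
$$\eta:=\psi^{*t},\qquad \kappa:=\eta*\mathsf U(\{0,\dots,H-1\}).$$
The law $\eta$ is symmetric and $r$-bounded. The law $\kappa$ is supported on $[-r,r+H]$.

### 6.1 Coupling One Cell

A *cell* consists of a kind, a target $T\in\mathbb Z_q$, and a value $Y\in\mathbb Z_q$. Its law is as follows.

- With probability $\theta$, draw $y\leftarrow\psi$. If $y=0$, the kind is *zero* and $T=Y=0$. Otherwise the kind is *small*, with $Y=y$ and $T=y-\Delta$.
- With probability $1-\theta$, the kind is *large*. Draw $T\leftarrow\mathbb Z_q$ and an independent $h\leftarrow\kappa$, and set $Y=T+\Delta+h$.

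The value $Y$ has law $\nu$. In every case,
$$Y=T+\Delta\cdot[\text{kind is not zero}]+h\cdot[\text{kind is large}].\tag{2}$$

> **Lemma 6.1 (Cell coupling).** Given a uniform $a\in\{0,\dots,Q-1\}$, one can sample a cell with the above law such that always
> $$|a/Q-T/q|\le2\theta,$$
> where $T$ is represented in $\{0,\dots,q-1\}$. The draw $h$ is independent of $a$, $T$, and the kind.

*Proof.* Let $F(x)=\Pr[T<x]$ for $x\in\{0,\dots,q\}$. The law of $T$ has a uniform component of weight $1-\theta$, so $|F(x)-x/q|\le\theta$.

Draw $V$ uniformly from $[a/Q,(a+1)/Q)$, and choose $T$ with $F(T)\le V<F(T+1)$. Since $V$ is uniform on $[0,1)$, this $T$ has the right law. Moreover,
$$T/q-\theta\le V<(T+1)/q+\theta .$$
Thus $|a/Q-T/q|\le\theta+\max(1/Q,1/q)\le2\theta$ by (P). Draw the kind from its conditional law given $T$, draw a fresh $h$, and define $Y$ by (2). ∎

### 6.2 An Atom at the Edge of the Support

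On input $(A,b)$, the procedure $\mathsf{Edge}$ does the following.

1. Apply Lemma 6.1 independently to every entry of $A$. Let $Y$ be the table of values.
2. Represent $b$ in $\{0,\dots,Q-1\}$. Let $\bar b$ be the representative of $\lfloor qb/Q\rfloor\bmod q$ in $(-q/2,q/2]$.
3. If $|\bar b|\le\Delta/4$, set $c=0$. Otherwise set $c=-\bar b+h_0$ for a fresh $h_0\leftarrow\kappa$.
4. Output $(Y,c)$.

> **Lemma 6.2 (One-sided error).** On a real table-LWE sample with any fixed secret $\mu$, the law of $Y[\mu]+c$ is the reduction modulo $q$ of
> $$\xi=\omega\,\mathbf 1_{\{0\}}+\eta*\zeta .$$
> Here $\zeta$ is a nonnegative measure on $\mathbb Z$ of mass $1-\omega$ that does not depend on $\mu$. It is supported on $[r,B-3r]$ and satisfies $\|\zeta\|_\infty\le1/H$.

*Proof.* Let $a_i$ and $T_i$ be the entries and targets of the $t$ read cells, represented as in Lemma 6.1. Let $e$ be the table error. Define the integer
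$$d:=\Bigl\lfloor\frac qQ\Bigl(\sum_ia_i+e\Bigr)\Bigr\rfloor-\sum_iT_i .$$
Then $\bar b\equiv\sum_iT_i+d\pmod q$. By Lemma 6.1, the bound $K/Q\le\theta$, and (1),
$$|d|\le2t\theta q+(t+1)\theta q+1\le\frac{q}{32pt}+1\le\frac{B}{16t}+1\le\frac\Delta4 .\tag{3}$$

Let $f$ count the read cells whose kind is not zero. Let $\ell$ count the large read cells, and call their smoothing draws $h_1,\dots,h_\ell$. Summing (2) gives
$$Y[\mu]\equiv\bar b-d+f\Delta+h_1+\dots+h_\ell\pmod q .\tag{4}$$
We distinguish three cases.

*Case 1: $f=0$.* This has probability $\omega$. All the $T_i$ vanish, so $\bar b=d$. By (3), $c=0$. All read values vanish too, so $Y[\mu]+c=0$.

*Case 2: $f\ge1$ and $|\bar b|\le\Delta/4$.* Here $c=0$. Put $Z=\bar b-d+f\Delta$, which lies in $[\Delta/2,\ t\Delta+\Delta/2]$.

We claim that $\ell\ge1$. Otherwise every read value lies in the support of $\psi$. Then $Y[\mu]$ is congruent to an integer in $[-r,r]$, and by (4) so is $Z$. This is impossible, since (1) gives $r<Z\le3B/4<q-r$.

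*Case 3: $f\ge1$ and $|\bar b|>\Delta/4$.* Put $Z=-d+f\Delta$, which lies in the same interval. By (4),
$$Y[\mu]+c\equiv Z+h_0+h_1+\dots+h_\ell .$$

In Cases 2 and 3, the error is therefore $Z$ plus between $1$ and $t+1$ independent draws from $\kappa$. These draws are independent of $Z$, of their number, and of the case. Separating one draw shows that these cases contribute $\zeta_0*\kappa$. Here $\zeta_0$ is nonnegative, has mass $1-\omega$, and is supported on
$$\bigl[\Delta/2-tr,\ \ t\Delta+\Delta/2+t(r+H)\bigr].$$

Set $\zeta=\zeta_0*\mathsf U(\{0,\dots,H-1\})$. Then $\zeta_0*\kappa=\eta*\zeta$ and $\|\zeta\|_\infty\le1/H$. By (1), the support of $\zeta$ starts at or above $\Delta/2-tr\ge r$. It ends at or below
$$3B/4+(t+1)(r+H)\le3B/4+3tH\le B-3r .$$
The joint law of the read cells and $e$ does not depend on $\mu$, so neither does $\zeta$. ∎

### 6.3 Filling the Interval Exactly

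> **Theorem 6.3 (Interval sampler).** Under (P), for every $B'\in[B,q]$ there is an interval sampler of length $B'$ and size $\operatorname{poly}(N,q,Q)$.

*Proof.* Put $I=\{0,\dots,B'-1\}$ and $I^\circ=\{r,\dots,B'-1-r\}$. The function $\eta*\mathbf 1_{I^\circ}$ is supported on $I$, is at most one, and equals one on $[2r,B'-1-2r]$. Hence
$$\mathbf 1_I-\eta*\mathbf 1_{I^\circ}=D_0+D_1,$$
where $D_0\ge0$ is supported on $[0,2r-1]$ and $D_1\ge0$ is supported on $[B'-2r,B'-1]$. Their total mass is $|I|-|I^\circ|=2r$.

Define
$$\alpha:=\mathbf 1_{I^\circ}-\frac1\omega\bigl(D_0*\zeta+D_1*\zeta^-\bigr).$$
By Lemma 6.2, both convolutions are supported on $I^\circ$. Their sum is at most $2r/H\le\omega$ at every point. Thus $\alpha\ge0$. Since $\eta$ is symmetric, $\xi^-=\omega\mathbf 1_{\{0\}}+\eta*\zeta^-$, and expanding gives
$$\mathbf 1_I=\alpha*\eta+\frac1\omega D_0*\xi+\frac1\omega D_1*\xi^- .\tag{5}$$

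The sampler chooses one of the following branches, together with an integer $x$.

- With probability $\alpha(x)/B'$, it draws all cells of $Y$ independently from $\psi$ and outputs $(Y,x)$. The type is $\psi$.
- With probability $D_0(x)/(\omega B')$, it computes $(Y,c)\leftarrow\mathsf{Edge}(A,b)$ and outputs $(Y,c+x)$. The type is $\nu$.
- With probability $D_1(x)/(\omega B')$, it computes $(Y,c)\leftarrow\mathsf{Edge}(A,b)$ and outputs $(-Y,-c+x)$. The type is $\nu$.

Taking total masses in (5) shows that these probabilities sum to one. On real input, the three branches have error laws $\eta$, $\xi$, and $\xi^-$, each shifted by $x$. So (5) gives property 1 of Definition 5.1.

Properties 2 and 3 are immediate in the first branch. In the other two, each cell of $Y$ depends only on its own uniform entry of $A$ and its own coins. It has law $\nu$, also after negation. The shift depends on $(A,b)$ only through $b$. On real input, $b$ is a function of the read entries and $e$. On ideal input, $b$ is independent of $A$. This proves both properties conditional on the branch and $x$. They remain true conditional on the type alone, because the law of the cells in question depends only on the type. ∎

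## 7 From LWE to Table LWE

### 7.1 The Reduction

> **Theorem 7.1.** A circuit of size $S$ has advantage at most
> $$(2M+1)\,\mathrm{Adv}_{n,Q,\chi}(S')+\tfrac12\sqrt{Q^n/J^t}$$
> on $M$ table-LWE samples with error law $\varphi$, where $S'=\operatorname{poly}(S,M,t,J,n,Q)$.

*Proof sketch.* Fix a vector $C_{ij}\in\mathbb Z_Q^n$ for each cell. Replace each table by LWE responses on these vectors, with a fresh secret and uniform row offsets. This change is undetectable even given $\mu$. The samples then depend on $\mu$ only through $\sum_iC_{i,\mu_i}$. This vector is nearly uniform and serves as an ordinary LWE secret. Appendix A.3 gives the full proof. ∎

### 7.2 Composition

Combining Theorems 4.1, 5.2, and 7.1 gives the concrete reduction.

> **Theorem 7.2.** Assume (P). A circuit of size $S$ has advantage at most
> $$(8qm+2)\,\mathrm{Adv}_{n,Q,\chi}(S')+4N\,\mathrm{Adv}_{k,q,\psi_0}(S')+\sqrt{Q^n/J^t}$$
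> on $m\le S$ samples of $\mathsf{LWR}(N,q,p)$, where $S'=\operatorname{poly}(S,N,q,Q,n)$. The same bound holds for $m$ samples of interval LWE.

Condition (P) does not involve $m$. The number of samples multiplies only a computational advantage.

### 7.3 Choosing the Public Parameters

> **Theorem 7.3 (LWR from LWE).** Suppose Assumption 2.3 holds with $\beta\in(1/2,1)$. Fix $\lambda\in(1/\beta-1,1)$ and put
> $$\delta:=\frac{\beta(1+\lambda)-1}{2}>0 .$$
> For every $C\ge1$, all sufficiently large $N$, and all integers $2^{(\log N)^\lambda}\le q\le N^C$ and $2\le p\le(\log N)^C$, the problem $\mathsf{LWR}(N,q,p)$ is $2^{(\log N)^{1+\delta}}$-hard. So is interval LWE, for any lengths in $[\lfloor q/p\rfloor,q]$.

*Proof.* Write $L=\log N$. The definition of $\delta$ and $\beta<1$ give
$$2\delta<\lambda,\qquad \beta(1+\lambda-\delta)>1+\delta .\tag{6}$$
Choose
$$k=\bigl\lceil2^{L^\delta}\bigr\rceil,\quad t=\Bigl\lfloor\frac{L^{\lambda-\delta}}5\Bigr\rfloor,\quad J=\Bigl\lfloor\frac N{2t}\Bigr\rfloor,\quad Q=\bigl\lceil L^{C+8}\bigr\rceil,\quad n=\Bigl\lfloor\frac{t\log J}{2\log Q}\Bigr\rfloor .$$
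All estimates below hold for sufficiently large $N$.

*The two LWE instances.* We have $n=\Theta(L^{1+\lambda-\delta}/\log L)$, so $L\le n\le L^2$ and $n\le Q\le n^{C+9}$. We also have $k\le q\le2^{(\log k)^{2/\delta}}$. Apply Lemma 2.4 to $(n,Q)$ and to $(k,q)$. It gives laws $\chi$ and $\psi_0$, bounded by $K=n^2$ and $R=k^2$. The corresponding problems are $2^{n^\beta/10}$-hard and $2^{k^\beta/10}$-hard.

*Condition (P).* The bound $tJ+k\le N$ is immediate. Next, $128pt^2K\le128L^{C+6}\le Q$. Finally, $400pt^2R\le2^{4L^\delta}$, so
$$(400\,p\,t^2R)^{t+2}\le2^{4L^\delta(t+2)}\le2^{L^\lambda}\le q .$$

*The advantage.* For $S=2^{L^{1+\delta}}$, Theorem 7.2 has $S'=2^{O(L^{1+\delta})}$. By (6), both $n^\beta$ and $k^\beta$ exceed every constant multiple of $L^{1+\delta}$. Hence the two LWE terms are each at most $1/(3S)$. The remaining term is at most
$$J^{-t/4}=2^{-\Omega(L^{1+\lambda-\delta})},$$
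which is at most $1/(3S)$ because $\lambda-\delta>\delta$. ∎

The first LWE instance has a polynomial modulus, and it is the one that forces $\beta>1/2$. The quasi-polynomial modulus is needed only for the masks.

## 8 Applications

### 8.1 Basing LWR on Worst-Case Lattice Problems

We use the following published reduction.

> **Theorem 8.1 ([Reg09, PRS17]).** Let $q\ge2$ have bit length polynomial in $n$, and let $2\sqrt n<\sigma<q$. There is a quantum polynomial-time reduction from worst-case GapSVP and SIVP in dimension $n$, with approximation factor $\widetilde O(nq/\sigma)$, to decisional LWE in dimension $n$ and modulus $q$. The LWE errors are real, with density proportional to $e^{-\pi x^2/\sigma^2}$. The LWE oracle receives polynomially many samples and has non-negligible advantage.

*Proof of Theorem 1.1.* Suppose Assumption 2.3 fails for quantum circuits. Then for some $c$ and infinitely many $n$, a circuit of size $2^{n^\beta}$ breaks $\mathsf{LWE}(n,q,\Gamma_n)$ for some $n\le q\le2^{(\log n)^c}$. It uses polynomially many samples and has advantage at least $1/2$.

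Rounding the responses to integers turns this circuit into an oracle for Theorem 8.1 with $\sigma=3\sqrt n$. We obtain quantum circuits of size $2^{O(n^\beta)}$ for both lattice problems, with approximation factor at most $2^{(\log n)^{c+2}}$, in infinitely many dimensions. This contradicts the hypothesis. So Assumption 2.3 holds, and Theorem 7.3 applies. ∎

### 8.2 Weak PRFs from One Inner Product

> **Corollary 8.2.** Under the hypotheses of Theorem 7.3, let $p$ and $q$ be powers of two. Then $F_w(a)=\lfloor\langle a,w\rangle\rfloor_p$ is a weak PRF on uniform bit strings, secure for every polynomial number of examples. It satisfies
> $$F_{w+w'}(a)-F_w(a)-F_{w'}(a)\in\{0,1\}\pmod p .$$
> For $p=2$ and each key, it has a depth-two threshold circuit with $O(N\log q)$ gates and weights of magnitude less than $q$.

*Proof.* Ideal LWR labels are uniform. They have the same law as values of a random function unless two inputs coincide, which has probability at most $m^2q^{-N}$. Theorem 7.3 therefore gives security. The displayed relation, used in [BLMR13], is the carry identity for floors.

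For $p=2$, let $a_{ij}$ be the $j$-th bit of $a_i$, and put
$$X=\sum_{i,j}(2^jw_i\bmod q)\,a_{ij}.$$
Then $0\le X<qN\log q$ and $X\equiv\langle a,w\rangle\pmod q$. Hence
$$F_w(a)=\sum_{h=1}^{2N\log q}(-1)^{h+1}\,[X\ge hq/2],$$
which is a threshold of threshold gates. ∎

## AI Disclosure

An AI system developed the proofs and wrote this paper. The proofs have not been formally verified.

## References

- **[AA16]** J. Alperin-Sheriff and D. Apon. Dimension-preserving reductions from LWE to LWR. Cryptology ePrint Archive, 2016.
- **[AKPW13]** J. Alwen, S. Krenn, K. Pietrzak, and D. Wichs. Learning with rounding, revisited. CRYPTO 2013.
- **[BGMRR16]** A. Bogdanov, S. Guo, D. Masny, S. Richelson, and A. Rosen. On the hardness of learning with rounding over small modulus. TCC 2016-A.
- **[BLLSS15]** S. Bai, A. Langlois, T. Lepoint, D. Stehlé, and R. Steinfeld. Improved security proofs in lattice-based cryptography: using the Rényi divergence rather than the statistical distance. ASIACRYPT 2015.
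- **[BLMR13]** D. Boneh, K. Lewi, H. Montgomery, and A. Raghunathan. Key homomorphic PRFs and their applications. CRYPTO 2013.
- **[BLPRS13]** Z. Brakerski, A. Langlois, C. Peikert, O. Regev, and D. Stehlé. Classical hardness of learning with errors. STOC 2013.
- **[BPR12]** A. Banerjee, C. Peikert, and A. Rosen. Pseudorandom functions and lattices. EUROCRYPT 2012.
- **[DM13]** N. Döttling and J. Müller-Quade. Lossy codes and a new variant of the learning-with-errors problem. EUROCRYPT 2013.
- **[DORS08]** Y. Dodis, R. Ostrovsky, L. Reyzin, and A. Smith. Fuzzy extractors. SIAM Journal on Computing, 2008.
- **[GKPV10]** S. Goldwasser, Y. Kalai, C. Peikert, and V. Vaikuntanathan. Robustness of the learning with errors assumption. ICS 2010.
- **[GVV22]** A. Gupte, N. Vafa, and V. Vaikuntanathan. Continuous LWE is as hard as LWE & applications to learning Gaussian mixtures. FOCS 2022.
- **[Mic18]** D. Micciancio. On the hardness of learning with errors with binary secrets. Theory of Computing, 2018.
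- **[Mon18]** H. Montgomery. A nonstandard variant of learning with rounding with polynomial modulus and unbounded samples. PQCrypto 2018.
- **[MP13]** D. Micciancio and C. Peikert. Hardness of SIS and LWE with small parameters. CRYPTO 2013.
- **[NR23]** P. Newton and S. Richelson. A lower bound for proving hardness of learning with rounding with polynomial modulus. CRYPTO 2023.
- **[PRS17]** C. Peikert, O. Regev, and N. Stephens-Davidowitz. Pseudorandomness of Ring-LWE for any ring and modulus. STOC 2017.
- **[PW08]** C. Peikert and B. Waters. Lossy trapdoor functions and their applications. STOC 2008.
- **[Qia26]** C. Qian. Information loss is all you need: TC⁰ pseudorandomness from worst-case lattices. arXiv:2611.05136, 2026.
- **[Reg09]** O. Regev. On lattices, learning with errors, random linear codes, and cryptography. Journal of the ACM, 2009.
- **[Sch87]** C. P. Schnorr. A hierarchy of polynomial time lattice basis reduction algorithms. Theoretical Computer Science, 1987.
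- **[Var26]** G. Vardi. Hardness of learning juntas and decision trees from subexponential LWE. arXiv:2611.41514, 2026.
- **[YZ21]** Y. Yu and J. Zhang. Smoothing out binary linear codes and worst-case sub-exponential hardness for LPN. CRYPTO 2021.

## A Proofs of the Reductions

### A.1 Many samples from few

*Proof of Lemma 2.4.* Put $K_0=\lceil\sqrt n\log n\rceil$ and $S=2^{n^\beta/10}$. For an integer vector $e\in[-K_0,K_0]^{m_0}$, let $\chi_e$ be the law of $\langle e,x\rangle$ with $x\leftarrow\{0,1\}^{m_0}$. This law is bounded by $m_0K_0\le n^2$. It depends only on how often each value occurs in $e$. So the set $\mathcal E$ of these laws satisfies
$$|\mathcal E|\le(m_0+1)^{2K_0+1}=2^{O(\sqrt n\log^2n)} .$$

Suppose that every $\chi\in\mathcal E$ has a distinguisher $\mathcal D_\chi$ of size $S$ and advantage above $1/S$. We contradict Assumption 2.3.

Write the $m_0$ input samples as $(A,b)$, with $A\in\mathbb Z_q^{n\times m_0}$. A *derived sample* is $(Ax,\langle b,x\rangle)$ for a fresh $x\leftarrow\{0,1\}^{m_0}$. For each $\chi\in\mathcal E$, run $\mathcal D_\chi$ on $\lceil8nS^2\rceil$ independent lists of derived samples. In each list, shift the secret by a fresh uniform vector. Accept if, for some $\chi$, the acceptance frequency differs by more than $1/(2S)$ from the acceptance probability of $\mathcal D_\chi$ on ideal samples.

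This circuit has size $|\mathcal E|\,S^3\operatorname{poly}(n)\le2^{n^\beta}$. In particular, it uses at most $2^{n^\beta}$ derived samples.

The maps $x\mapsto Ax$ form a universal family for every $q$, since two distinct binary vectors differ by $\pm1$ in some coordinate. We apply Lemma 2.1 to each input law.

*Ideal input.* Each derived sample is within $2^{-n}$ of an independent uniform sample, jointly with $(A,b)$. The total error is $o(1)$. Hoeffding's inequality bounds the acceptance probability by $2|\mathcal E|e^{-4n}+o(1)=o(1)$.

*Real input.* The error vector $e$ lies in $[-K_0,K_0]^{m_0}$ with probability $1-o(1)$. Fix such an $e$ and the secret, and take $\Lambda(x)=\langle e,x\rangle\bmod q$. Each derived sample is within $2^{-n}$ of an independent sample of $\mathsf{LWE}(n,q,\chi_e)$, jointly with $A$. By Hoeffding's inequality, the test for $\chi_e$ accepts with probability $1-o(1)$.

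The advantage is $1-o(1)$, a contradiction. Hence some $\chi\in\mathcal E$ gives an $S$-hard problem. ∎

### A.2 From table LWE to interval LWE

*Proof of Theorem 5.2.* The reduction first draws uniform $s_{ij}\in\mathbb Z_q^k$ for all cells and a uniform $w_0\in\mathbb Z_q^N$. For each $l\le M$, it applies the sampler of length $B_l$ to the $l$-th table sample and obtains $(Y,c)$. It draws fresh uniform
$$g\in\mathbb Z_q^k,\qquad u\in\mathbb Z_q^t,\qquad g'\in\mathbb Z_q^{N-tJ-k},$$
and outputs $(v,y)$, where
$$X_{ij}=\langle s_{ij},g\rangle+Y_{ij}+u_i,\qquad v=(X,g,g'),\qquad y=\sum_iu_i-c+\langle v,w_0\rangle .$$

Let $\mathbf 1_\mu\in\{0,1\}^{t\times J}$ indicate the read cells, and define
$$w=w_0+\Bigl(\mathbf 1_\mu,\ -\sum_is_{i,\mu_i},\ 0\Bigr).$$
Substitution gives
$$y=\langle v,w\rangle-(Y[\mu]+c).\tag{7}$$

To *erase* a cell $(i,j)$ means to replace $\langle s_{ij},g\rangle+Y_{ij}$ by a fresh uniform residue in each of the $M$ samples. Write $\epsilon_2=\mathrm{Adv}_{k,q,\psi_0}(S')$.

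**Game 0.** The distinguisher receives real interval-LWE samples.

**Game 1.** Run the reduction on real table samples, with all unread cells erased.

*Difference.* Fix $\mu$, the mask secrets, and all sampler outputs. The unread entries of $X$ are independent and uniform. Each read entry is uniform because of its own offset $u_i$. Thus the vectors $v$ are independent and uniform, and they are independent of the errors $Y[\mu]+c$.

Identity (7) involves no unread value of $Y$, so it still holds. By property 1 of the sampler, the errors are independent with the required interval laws. The shift $w_0$ makes $w$ uniform and independent of the vectors and errors. Hence Games 0 and 1 have the same law.

**Game 2.** Run the reduction on real table samples, with no cell erased.

*Difference.* Restore the unread cells one at a time. To analyze one step, choose $\mu$ and an unread cell $(i,j)$. Take an LWE challenge $(g_l,z_l)_{l\le M}$ with error law $\psi_0$, whose secret plays the role of $s_{ij}$. Subtract fresh $\psi_0$ noise from each $z_l$, so that the error law becomes $\psi$.

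Use $g_l$ as the vector $g$ of sample $l$. Generate the type, the shift, and all other cells as in the game. Then fill in $\langle s_{ij},g\rangle+Y_{ij}$ as follows.

- If the type is $\psi$, use $z_l$.
- If the type is $\nu$, use $z_l$ with probability $\theta$, and a fresh uniform residue otherwise.

By property 2, $Y_{ij}$ is independent of everything else given the type. So a real challenge gives the unerased cell with exactly the right joint law. An ideal challenge gives the erased cell. Nothing else in the game uses $s_{ij}$. The total difference is at most $tJ\epsilon_2$.

**Game 3.** Run the reduction on ideal table samples, with no cell erased.

*Difference.* This is the reduction's advantage against table LWE.

**Game 4.** Run the reduction on ideal table samples, with every cell erased.

*Difference.* By property 3, the preceding hybrid argument applies to every cell. The difference is at most $tJ\epsilon_2$.

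In Game 4, the vector $v$ is uniform and independent of $u$ and $c$. So $\sum_iu_i$ makes $y$ uniform and independent of $v$. This is the ideal interval-LWE law. Adding the differences and using $tJ\le N$ proves the theorem. ∎

### A.3 From LWE to table LWE

*Proof of Theorem 7.1.* Write $\epsilon_1=\mathrm{Adv}_{n,Q,\chi}(S')$. All arithmetic is modulo $Q$.

**Game 0.** The distinguisher receives real table-LWE samples.

**Game 1.** Draw $\mu$ and uniform vectors $C_{ij}\in\mathbb Z_Q^n$, and set $\tau=\sum_iC_{i,\mu_i}$. For each sample, draw uniform $\rho\in\mathbb Z_Q^n$ and $u\in\mathbb Z_Q^t$, and independent $e_0,e_{ij}\leftarrow\chi$. Output
$$A_{ij}=\langle C_{ij},\rho\rangle+e_{ij}+u_i,\qquad b=\sum_iu_i+\langle\tau,\rho\rangle+e_0 .$$

*Difference.* Change one sample at a time. Choose $\mu$, and take an LWE challenge $(d_{ij},z_{ij})$ indexed by the unread cells. Draw each $C_{i,\mu_i}$ uniformly and put $C_{ij}=C_{i,\mu_i}+d_{ij}$ for $j\ne\mu_i$. All the vectors $C_{ij}$ are independent and uniform, and the other samples can be generated from them.

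For the sample being changed, draw uniform $u_i'$ and independent $e_0,e_1,\dots,e_t\leftarrow\chi$. Set
$$A_{i,\mu_i}=u_i'+e_i,\qquad A_{ij}=u_i'+z_{ij}\quad(j\ne\mu_i),\qquad b=\sum_iu_i'+e_0 .$$

If the challenge is real with secret $\rho$, substitute $u_i=u_i'-\langle C_{i,\mu_i},\rho\rangle$. This offset is uniform and independent of $\rho$, and the result is a sample of Game 1.

If the challenge is ideal, then $A$ is uniform and independent of the vectors $C_{ij}$ and of $e_0,\dots,e_t$. Moreover,
$$b=A[\mu]+e_0-e_1-\dots-e_t .$$
This is a sample of Game 0. The total difference is at most $M\epsilon_1$.

**Game 2.** Replace $\tau$ by an independent uniform vector.

*Difference.* Game 1 uses $\mu$ only through $\tau$. The maps $\mu\mapsto\sum_iC_{i,\mu_i}$ form a universal family, because two distinct secrets read different cells in some row. Lemma 2.1 bounds the difference by $\frac12\sqrt{Q^n/J^t}$.

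**Game 3.** Replace $\langle\tau,\rho\rangle+e_0$ by a fresh uniform residue in every sample.

*Difference.* The pairs $(\rho,\langle\tau,\rho\rangle+e_0)$ are LWE samples with secret $\tau$, and nothing else uses $\tau$. The difference is at most $\epsilon_1$. The response $b$ is now uniform and independent of all other values.

**Game 4.** Replace every $\langle C_{ij},\rho\rangle+e_{ij}$ by a fresh uniform residue.

*Difference.* Change one sample at a time. Its entries are LWE responses on the vectors $C_{ij}$ with secret $\rho$, and $\rho$ is no longer used elsewhere. The total difference is at most $M\epsilon_1$.

Game 4 is the ideal table-LWE experiment. Adding the four differences proves the theorem. ∎
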